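\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cp}{\mathbb{CP}^3}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\title{$J$-holomorphic curves of large genus in nearly Kähler six-manifolds with torus symmetry}
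\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\noindent
We construct closed, simple $J$-holomorphic curves of arbitrarily large genus in every compact, simply-connected nearly Kähler six-manifold with a $\TT$-action whose multi-moment map has a non-degenerate maximum. This covers the inhomogeneous examples of Foscolo and Haskins. In the homogeneous $S^3\times S^3$ and in $S^6$ we obtain embedded curves. Those in $S^6$ are linearly full and have non-zero torsion.
\end{abstract}

\section{Introduction}
Closed $J$-holomorphic curves in a nearly Kähler six-manifold are minimal surfaces, and they are the links of associative cones. Their expected dimension is zero in every genus \cite{Br3}, and there is no symplectic form to force their existence. Curves of genus at least two have so far been found by translating the problem into a different one, which is possible only in special manifolds.

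In $\cp$ and in the flag manifold, such curves are twistor lifts of minimal surfaces in $S^4$ and $\mathbb{CP}^2$ \cite{ES}. These are plentiful, see \cite{La,Br2} and more recently \cite{KKMS,Ca}. In $S^6$ there are R. Bryant's null-torsion curves \cite{Br1}, which come from algebraic geometry, and special Legendrian surfaces in an equator, such as those of M. Haskins and N. Kapouleas \cite{HK}. The remaining curves in $S^6$ are linearly full and have non-zero torsion \cite{BVW}. Tori of this kind are accessible through integrable systems \cite{BPW}, but we know of no earlier simple example of higher genus. The same is true of the homogeneous $S^3\times S^3$, whose curves were studied in \cite{BDDV}, and of the two inhomogeneous structures of L. Foscolo and M. Haskins \cite{FH}, which are not explicit.

All six of these manifolds have a two-torus of automorphisms, and hence a multi-moment map $\nu$ in the sense of G. Russo and A. Swann \cite{RS}. For $\cp$, B. Aslan \cite{As} related $\nu$ to circle-invariant curves and observed that its extremal orbits are Clifford tori. The aim of this article is to produce curves of large genus from the geometry near such an orbit, with no twistor fibration and no integrable system.

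\subsection*{Summary of Results}
Curves are connected unless stated otherwise. A curve is \emph{simple} if it is not a multiple cover.

\begin{main}\label{A}
Let $M$ be a compact, simply-connected, strictly nearly Kähler six-manifold with an effective $\TT$-action by automorphisms. Assume that $\nu$ has a positive local maximum along an orbit, with Hessian non-degenerate in the normal directions. Then $M$ contains closed, simple, immersed $J$-holomorphic curves of arbitrarily large genus.
\end{main}

The hypothesis holds for both Foscolo--Haskins manifolds, see Proposition \ref{FHprop}.

\begin{main}\label{B}
The homogeneous nearly Kähler manifolds $S^3\times S^3$ and $S^6$ contain closed, embedded $J$-holomorphic curves of arbitrarily large genus. In $S^6$ they can be chosen linearly full and with non-zero torsion.
\end{main}

The curves in $S^6$ give associative cones in $\R^7$ with an isolated singularity, which are neither special Lagrangian nor of null-torsion type. The method does not prescribe the genus, and we do not prove embeddedness in Theorem \ref{A}.

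\medskip
In \textbf{section \ref{background}} we introduce twisted curves, which close up only modulo the torus. It is enough to realise an open set of monodromies, because finite monodromy gives closed curves. The device of varying a monodromy continuously and closing up at rational values is borrowed from \cite{HHT}.

\textbf{Section \ref{smoothing}} contains a smoothing theorem for nodal curves. The Nijenhuis tensor pushes the two ends of a neck $xy=\varepsilon$ apart by a multiple of $\bar\varepsilon\log|\varepsilon|$. So two curves which narrowly miss each other can be joined, provided that the forces exerted by the necks balance. Logarithmic matching and balancing are familiar from doubling constructions \cite{KY}, and the analytic framework is that of \cite{MS}.

In \textbf{section \ref{webs}} we arrange the balancing by adding components and nodes until the configuration becomes rigid. This is inspired by the way obstructions are removed in \cite{GHS}.

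\textbf{Section \ref{maximum}} proves Theorem \ref{A}. The construction is applied twice: first to a linear model at the maximum of $\nu$, and then to $M$. \textbf{Section \ref{examples}} treats the examples.

\section{Background}\label{background}
\subsection{Nearly Kähler six-manifolds}
We regard the tangent spaces of an almost complex manifold as complex vector spaces. The Nijenhuis tensor $\cN$ is normalised by $\alpha(\cN(a,b))=(\dd\alpha)^{0,2}(a,b)$ for all $(1,0)$-forms $\alpha$. It is antilinear in both arguments. A strictly nearly Kähler six-manifold is real analytic, and after scaling it has local unitary coframes with
\begin{equation}\label{structure}
\omega=\frac i2\sum\omega_k\wedge\bar\omega_k,\qquad \Psi=\omega_1\wedge\omega_2\wedge\omega_3,\qquad \dd\omega=3\im\Psi,\qquad \cN(a,b)=\overline{a\times b}.
\end{equation}
If $\xi_1,\xi_2$ generate a torus of automorphisms, the multi-moment map $\nu=\omega(\xi_1,\xi_2)$ satisfies
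\begin{equation}\label{dnu}
\dd\nu=3\im\Psi(\xi_1,\xi_2,\cdot).
\end{equation}
Hence a critical orbit with $\nu\neq0$ is a $J$-holomorphic torus. Moreover, $\nu$ does not vanish identically.

We need a slightly larger class of spaces. Let $T$ be $\TT$ or $\R^2$, with Lie algebra $\ft$. A \emph{$T$-space} is an almost complex six-manifold with a nowhere vanishing $(3,0)$-form $\Psi$, a two-form $\beta$ with $\dd\beta=\im\Psi$, and an action of $T$ preserving $J,\Psi,\beta$. A \emph{symmetry} is a $T$-invariant vector field preserving $J,\Psi,\beta$. In the nearly Kähler case we take $\beta=\omega/3$.

\begin{lma}\label{killing}
On a compact, simply-connected nearly Kähler $T$-space, every germ of a $T$-invariant vector field preserving $J$ extends to a symmetry.
\end{lma}
\begin{proof}
By \eqref{structure}, the metric is a constant multiple of $\re\operatorname{tr}\cN(a,\cN(b,\cdot))$. So the germ is Killing, and it extends globally by analyticity \cite{No}. The extension preserves $J$ and commutes with $T$, again by analyticity.
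\end{proof}

\subsection{Twisted curves}
\begin{defn}
A \emph{twisted curve} in a $T$-space $M$ consists of a closed Riemann surface $\Sigma$, a homomorphism $m\colon\pi_1(\Sigma)\to T$ called the monodromy, and an $m$-equivariant $J$-holomorphic immersion $\varphi\colon\tilde\Sigma\to M$.
\end{defn}
Invariant tensors and the normal bundle $N$ descend to $\Sigma$. For fixed $m$, twisted curves are the critical points of $\cA(\varphi)=\int_\Sigma\varphi^*\beta$, whose first variation along $w$ is $\int\iota_w\im\Psi$. Let $D\colon\Gamma(N)\to\Omega^{0,1}(N)$ be the linearised Cauchy--Riemann operator. We call the elements of $\ker D$ \emph{Jacobi fields}. They satisfy unique continuation. Applying $\dd\im\Psi=0$ to a two-parameter variation gives
\begin{equation}\label{green}
\dd\im\Psi(w,v,\dd\varphi)=\im\Psi(w,Dv,\dd\varphi)-\im\Psi(v,Dw,\dd\varphi).
\end{equation}
So $D$ is symmetric for the pairing $\langle w,h\rangle=\int\im\Psi(w,h,\dd\varphi)$, and its cokernel is dual to its kernel.

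Fix a complement $E$ of the image of $D$, and carry it to nearby surfaces by parallel transport. By the implicit function theorem, for every nearby monodromy and almost complex structure there is a unique small normal graph, orthogonal to $\ker D$, which is holomorphic up to an error $h\in E$. The first variation of $\cA$ at this graph is $\langle w,h\rangle+o(|h|)$. We will use the following consequence several times.
\begin{itemize}
\item[$(*)$] If the first variation of $\cA$ vanishes along vector fields close to a basis dual to $E$, then $h=0$.
\end{itemize}
Since $\cA$ is invariant under symmetries, we obtain:

\begin{lma}\label{persist}
If all Jacobi fields of a twisted curve come from symmetries, then the curve deforms smoothly to every nearby monodromy.
\end{lma}

\begin{lma}\label{closing}
Let $M$ be compact and $T=\TT$. Suppose that the twisted curves of some genus $g\geq2$ which meet a two-dimensional orbit realise a non-empty open set of monodromies. Then $M$ contains closed, simple, immersed curves of arbitrarily large genus.
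\end{lma}
\begin{proof}
The open set contains homomorphisms whose image $\Gamma$ is finite and arbitrarily large. The corresponding $\Gamma$-cover of $\Sigma$ is a closed immersed curve. It covers a simple curve $\Sigma'$ \cite[Chapter 2]{MS}. This cover is unbranched, so $\Sigma'$ is immersed and has genus at least two. The group $\Gamma$ acts on $\Sigma'$. The kernel of this action lies in a finite isotropy group of $T$, so its order is bounded. By Hurwitz's bound, the genus of $\Sigma'$ tends to infinity with $|\Gamma|$.
\end{proof}

For a closed $\ft$-valued one-form $\alpha$ on $\Sigma$, let $\alpha^\sharp\in\Omega^{0,1}(\varphi^*TM)$ be the $(0,1)$-part of its image under the infinitesimal action. A solution of $\bar\partial_J\varphi=\alpha^\sharp$ becomes a twisted curve, with a different monodromy, after applying $\exp(-\int\alpha)$. For a Jacobi field $w$, the number $\langle w,\alpha^\sharp\rangle$ depends only on the cohomology class of $\alpha$.

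\section{Smoothing nodal curves}\label{smoothing}
\subsection{Configurations}
A \emph{configuration} consists of finitely many twisted curves, joined into a connected graph by finitely many \emph{nodes}. A node $e$ is a pair of points $p_e,q_e$ together with $g_e\in T$ such that $\varphi(p_e)=g_e\varphi(q_e)$. All these points must be distinct on the closed surfaces. We choose holomorphic coordinates $x,y$ centred at $p_e,q_e$, with tangent vectors $t_e,t_e'$, and identify tangent spaces by $g_e$. We require that
\begin{equation}\label{node}
B_e=\Psi(\cdot,t_e,t'_e)\colon\ft\to\C\ \text{ is an isomorphism},\qquad c_e=\Psi(\cN(t_e,t_e'),t_e,t_e')>0.
\end{equation}
The first condition says that the two branches are transversal in the local quotient by $T$. In a nearly Kähler manifold it implies the second, as $c_e=|t_e\times t_e'|^2$.

Let $\cK$ be the direct sum of the spaces of Jacobi fields of the components. For $w\in\cK$ put
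\[
(Lw)_e=\Psi\big(w(q_e)-w(p_e),t_e,t_e'\big).
\]
The elements of $\cK_0=\ker L$ are called \emph{flexes}. The symmetries induce a subspace $\cK_{\rm sym}\subset\cK_0$.

\begin{defn}
A configuration is \emph{tight} if
\begin{itemize}
\item deleting any one node creates no new flexes, and
\item $\cK_0=\cK_{\rm sym}\oplus\cK_1$, where every non-zero $w\in\cK_1$ has $\langle w,\alpha^\sharp\rangle\neq0$ for some closed $\alpha$.
\end{itemize}
\end{defn}

On a neck $\{xy=\varepsilon,\ |x|,|y|\leq1\}$ we write $\rho=|x|+|y|$ and measure derivatives in the cylindrical metric $|\dd x/x|$.

\begin{thm}\label{glue}
Given a tight configuration, there are a complement $\cK'$ of $\cK_0$ and a ball $\mathcal B\subset\cK'$ about $0$ with the following property. For every small $\lambda>0$ there is a smooth family of twisted curves $\varphi_{\lambda,s}$, $s\in\mathcal B$, in which every node is replaced by a neck, such that:
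\begin{itemize}
\item[(a)] on compact sets away from the nodes, $\varphi_{\lambda,s}$ is the normal graph of $\lambda(s+o(1))$, with the error measured in $C^1$ jointly in $s$ and the point;
\item[(b)] on each neck, $\dd\varphi_{\lambda,s}=t_e\,\dd x+t_e'\,\dd y+O((\rho+\lambda)\rho)$;
\item[(c)] the space of Jacobi fields of $\varphi_{\lambda,s}$ has dimension at most $\dim\cK_0$.
\end{itemize}
\end{thm}

\subsection{Proof of Theorem \ref{glue}}
We drop the index $e$ where possible.

\paragraph{Step 1: the unknowns.}
Choose a space $E_1$ of forms $\alpha^\sharp$ dual to $\cK_1$, and a space $E_{\rm sym}$ of $(0,1)$-forms which is dual to $\cK_{\rm sym}$ and annihilates $\cK_1$. Then $E_0=E_1\oplus E_{\rm sym}$ is dual to $\cK_0$. Let $\cK'$ be its annihilator, and enlarge $E_0$ to a space $E$ dual to $\cK$. All these forms can be taken to vanish near the nodes. On nearby maps, $E_1$ is defined by the same forms $\alpha$, and the rest of $E$ by parallel transport.

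In a chart centred at a node in which $J(0)=i$, the Cauchy--Riemann equation has the form
\[
F(U):=\bar\partial U-Q_U(\partial U)=0,
\]
where $Q_U$ is antilinear and $Q_0=0$. A quadratic change of coordinates removes the first-order terms of $Q_U(V)$ which are complex linear in $U$ or symmetric in $U,V$. What remains is
\begin{equation}\label{Q}
Q_U(V)=-\tfrac12\cN(U,V)+O(|U|^2|V|).
\end{equation}
We scale $x$ and $y$ once and for all, so that $E$ vanishes on the unit discs and the two branches are small in $C^3$ there.

Put $\eta=\lambda/\log\lambda^2$. The parameters are $s\in\cK'$, twists $\theta_e\in\ft$, and neck sizes $\varepsilon_e=\eta\hat\varepsilon_e$. Here $s$ and $\theta$ are bounded, and $\hat\varepsilon_e$ stays in a compact subset of $\C^*$.

On the disjoint union of the components, the unknowns are a map $\tilde\varphi=\exp_\varphi v$ with $\|v\|_{C^{2,1/2}}\leq C\lambda$, a Beltrami coefficient $\mu\in C^{1,1/2}$ vanishing on the unit discs, and $h\in E$. In the chart, let $U^+(x)$ represent $\tilde\varphi$ near $p$, and let $U^-(y)$ represent $\exp(\lambda\theta)g\tilde\varphi$ near $q$. Set
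\[
\delta=U^-(0)-U^+(0)=O(\lambda),\qquad \ell=\log|\varepsilon|^2,\qquad \sigma=\frac\delta\ell-\bar\varepsilon\,\cN(t,t').
\]
Note that $\delta/\ell=O(\eta)$. On the neck the unknown is a function $W$, and we define
\[
U=U^+(x)+U^-(y)-U^-(0)+\frac\delta\ell\log|x|^2+W.
\]

\paragraph{Step 2: the neck.}
Given $v$, we solve
\begin{equation}\label{neck}
F(U)=F(U^+)+F(U^-)+\sigma\frac{\dd\bar x}{\bar x}.
\end{equation}
Written out, this is
\begin{equation}\label{neck2}
\bar\partial W=\sum_\pm(Q_U-Q_{U^\pm})(\partial U^\pm)-\bar\varepsilon\,\cN(t,t')\frac{\dd\bar x}{\bar x}+Q_U\Big(\frac{\delta}{\ell}\frac{\dd x}{x}+\partial W\Big).
\end{equation}
Use the cylindrical norms $C^{2,1/2}$ and $C^{1,1/2}$, weighted so that $\rho^{1/2}$ has size one. Then $\bar\partial$ has a right inverse bounded independently of $\varepsilon$. To obtain it, split the right-hand side at the middle of the neck. Apply the Cauchy transform in the $x$-plane to one half and in the $y$-plane to the other, and subtract the values at the origins.

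For $W=0$ we have
\[
U-U^+=t'y+O\big((\lambda+|y|)|y|+|\eta\log|x||\big),\qquad \partial U^+=t\,\dd x+O((\lambda+|x|)|x|),
\]
and symmetrically for $U^-$. By \eqref{Q}, the leading part of the sum in \eqref{neck2} is
\[
-\tfrac12\cN(t',t)\,\bar y\,\dd\bar x-\tfrac12\cN(t,t')\,\bar x\,\dd\bar y=\bar\varepsilon\,\cN(t,t')\frac{\dd\bar x}{\bar x}.
\]
This cancels the second term. Everything else is $O\big(|\eta|(\lambda+\rho(1+|\log\rho|))\big)$, with the same bound for derivatives. Since $\rho\geq|\varepsilon|^{1/2}$, this has weighted norm $O(\eta)$.

The right-hand side of \eqref{neck2} has small Lipschitz constant in $W$, because the discs are small. Its Lipschitz constant in $v$ is $O(1/|\ell|)$, the largest contribution coming from $\delta/\ell$. The contraction principle gives a solution $W=W(v)$ of norm $O(\eta)$, with Lipschitz constant $O(1/|\ell|)$ in $v$.

\paragraph{Step 3: the components.}
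Let $\chi$ be a cut-off function on the neck which equals $1$ where $|x|,|y|\leq\frac12$ and vanishes near both ends. Define the glued map $\hat\varphi$ to be $U$ in the middle of the neck, $U^\pm+\chi(U-U^\pm)$ on the two end annuli, and $\tilde\varphi$ elsewhere. On the end annuli,
\[
F(\hat\varphi)=(1-\chi)F(U^\pm)+\chi F(U)+R.
\]
The term $R$ is supported in these annuli. It has norm $O(\eta)$ and Lipschitz constant $O(1/|\ell|)$ in $v$, because this is true of $U-U^\pm$ there. Identifying $F$ with $\bar\partial_J$ in the charts, we solve
\begin{equation}\label{outer}
\bar\partial_{J,\mu}\tilde\varphi=h-R,\qquad \delta_e\in\C\,\cN(t_e,t_e')\quad\text{for all }e
\end{equation}
on the disjoint union of the components.

Without $R$, the linearisation of \eqref{outer} in $(v,\mu,h)$ is surjective. The normal part is solvable by the choice of $E$. The tangential part can be solved on the unit discs with arbitrary values at $p_e$ and $q_e$, and $\mu$ absorbs what is left outside the discs. These arbitrary values take care of the condition on $\delta$, since $t,t',\cN(t,t')$ is a basis by \eqref{node}.

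The same argument gives a solution $(v_{s,\theta},\mu_{s,\theta},0)$ of the linearised problem with twist $\theta$ and normal part $s$, depending linearly on $(s,\theta)$. Fixing a right inverse, the contraction principle solves \eqref{outer} with
\begin{equation}\label{size}
v=\lambda v_{s,\theta}+O(\eta),\qquad h=O(\eta).
\end{equation}
By \eqref{neck} and \eqref{outer}, the glued map satisfies
\begin{equation}\label{glued}
\bar\partial_{J,\mu}\hat\varphi=h+\sum_e\chi\,\sigma_e\frac{\dd\bar x}{\bar x}.
\end{equation}
It satisfies (b), since $|\varepsilon|\leq\rho^2$. In particular it is an immersion.

\paragraph{Step 4: matching and balancing.}
It remains to arrange $\sigma=0$ and $h\in E_0$. The vector $\sigma_e$ is a multiple of $\cN(t_e,t_e')$, so it is determined by $\hat\sigma_e=\Psi(\sigma_e,t_e,t_e')/\eta$. From \eqref{size} and $\ell/\log\lambda^2\to1$ we get
\begin{equation}\label{match}
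\hat\sigma_e=(Ls)_e+B_e\theta_e-c_e\overline{\hat\varepsilon_e}+o(1).
\end{equation}

Next, remove discs of a small radius $r$ about all $p_e$ and $q_e$. On the remainder, $\hat\varphi$ is a graph of size $O(\lambda)$. So $D$ applied to its normal part equals the normal part of \eqref{glued}, up to $O(\lambda^2)=o(\eta)$. Pair this with $w\in\cK$ and apply \eqref{green}.

The field $v$ contributes $O(\lambda^2)$ to the boundary integrals, because $\tilde\varphi$ is holomorphic on the removed discs. On $|x|=r$ we have $U-U^+=\varepsilon t'/x+O(|\eta\log r|)$, which contributes
\begin{equation}\label{force}
\oint_{|x|=r}\im\Psi(w,U-U^+,\dd\varphi)=-2\pi\re\big(\varepsilon\Psi(w(p),t,t')\big)+O(|\eta\, r\log r|)+o(\eta).
\end{equation}
At $q$ the roles of $t$ and $t'$ are exchanged. Letting first $\lambda$ and then $r$ tend to zero, we find
\begin{equation}\label{balance}
\eta^{-1}\langle w,h\rangle=-2\pi\re\sum_e\hat\varepsilon_e(Lw)_e+\Lambda_w(\hat\sigma)+o(1),
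\end{equation}
where $\Lambda_w$ is a fixed real-linear function, coming from the last term of \eqref{glued}.

The errors in \eqref{match} and \eqref{balance} tend to zero in $C^1$ with respect to $(s,\theta,\hat\varepsilon)$. To see this, note that replacing $\varepsilon$ by $b\varepsilon$, with $b$ near $1$, can be realised on a fixed neck: precompose $\varphi$ with a diffeomorphism equal to $y\mapsto by$ on the disc, and pull back the complex structure. The equations then depend smoothly on $(s,\theta,b)$ and $v/\lambda$ in fixed Banach spaces. The errors in Steps 2 and 3 are Taylor remainders, and their first two derivatives in these variables obey the same bounds. Hence $\hat\sigma$, $h/\eta$ and $(v-\lambda v_{s,\theta})/\eta$ are bounded in $C^2$, and uniform convergence implies $C^1$ convergence.

The equations $\sigma=0$, $h\in E_0$ are therefore equivalent to a $C^1$-small perturbation of the linear system
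\begin{equation}\label{limit}
(Ls)_e+B_e\theta_e=c_e\overline{\hat\varepsilon_e},\qquad \re\sum_e\hat\varepsilon_e(Lw)_e=0\quad\text{for all }w\in\cK'.
\end{equation}
This system is invertible in $(s,\hat\varepsilon)$. Indeed, if $\theta=0$, taking $w=s$ gives $\sum c_e|\hat\varepsilon_e|^2=0$, and then $Ls=0$.

We need a solution with all $\hat\varepsilon_e\neq0$. By tightness, the functional $\re(Lw)_e$ is a real linear combination of the real and imaginary parts of the other components of $Lw$. So the second equation in \eqref{limit} has a solution with $\hat\varepsilon_e\neq0$. A generic solution $\hat\varepsilon^0$ then has no vanishing component. For $s_0\in\mathcal B$ put
\[
\theta_e=B_e^{-1}\big(c_e\overline{\hat\varepsilon^0_e}-(Ls_0)_e\big).
\]
The implicit function theorem gives exact solutions $(s,\hat\varepsilon)=(s_0,\hat\varepsilon^0)+o(1)$, with the error small in $C^1$ as a function of $s_0$. We label them by $s_0$.

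\paragraph{Step 5: conclusion.}
Now $\bar\partial_J\hat\varphi=h\in E_1\oplus E_{\rm sym}$. The first component is removed by a change of monodromy of size $O(\eta)$. The second vanishes by the argument for $(*)$, because symmetries preserve $\cA$. This gives twisted curves satisfying (a) and (b).

For (c), fix $\lambda$ and add $\tau\psi$ to the right-hand side of the equation, where $\psi$ is any smooth $(0,1)$-form on the glued curve. Distribute it between \eqref{neck} and \eqref{outer} with a partition of unity. Steps 2--4 go through for small $\tau\in\R$ and give solutions modulo $E_0$, smoothly in $\tau$. Differentiating at $\tau=0$ shows that $E_0$ surjects onto the cokernel of $D$. \qed

\section{Webs of twisted curves}\label{webs}
Let $p$ be a point of a $T$-space at which the action is locally free. Near $p$ there is a four-dimensional local quotient.

\begin{defn}
A \emph{web} at $p$ consists of five smooth two-parameter families of twisted curves, each curve carrying a distinguished disc, such that
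\begin{itemize}
\item the discs of each family foliate a neighbourhood of $p$ in the local quotient;
\item the five foliations are pairwise transversal, and $c_e>0$ at their intersections;
\item no non-zero antilinear endomorphism of $T_pM$ maps each of the five tangent lines $\C t_1,\dots,\C t_5$ into itself.
\end{itemize}
\end{defn}
These conditions are open. The last one implies that the $t_i$ span $T_pM$. It holds if $t_1,\dots,t_4$ are in general position and $t_5$ is not on the real projective plane through them. Indeed, an antilinear map preserving the first four lines is a multiple of the conjugation in that plane.

\begin{prop}\label{rigid}
Given a web, move $p$ slightly if necessary. Then finitely many leaves form a configuration such that:
\begin{itemize}
\item it contains the five leaves through $p$, has no node at $p$, and its graph has at least two independent cycles;
\item every flex, even after deleting a node, is induced near $p$ by a $T$-invariant vector field preserving $J$, and is determined by that field.
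\end{itemize}
Here we assume that germs of such fields extend to $M$.
\end{prop}
\begin{proof}
Move $p$ so that $\dim\ker D$ is constant in each family near the leaf through $p$. The Jacobi fields then form vector bundles over the leaf spaces. Order the families so that $t_1,t_2,t_3$ is a basis.

Choose leaf coordinates $a_i$ with values in $\R^2$, vanishing at $p$, such that $\dd a_1+\dd a_2+\dd a_3=0$ at $p$. Keep only the leaves with $|a_i|\leq r$ for $i\leq3$ and $|a_i|\leq r'$ for $i>3$, where $r'\ll r\ll1$. Any two of these leaves from different families meet exactly once near $p$, and we declare this point a node. Every leaf contains an open set which is covered by each of the first three families. For instance, on a leaf of the first family one can take a neighbourhood of the point $a_2=-a_1/2$.

Fix a countable dense set $S_\infty$ of leaves. Choose it so that, after the five central leaves are added, no point other than $p$ lies on three leaves. Suppose that a Jacobi field $w$ on a leaf of the $i$-th family has $\Psi(w,t_i,t_j)=0$ at all its nodes with $S_\infty$. Then $w$ vanishes on an open set, hence everywhere. By compactness, a finite subset $S_0\subset S_\infty$ already has this property for all leaves.

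So a flex of any finite $S\supset S_0$ is determined by its restriction to $S_0$. The space of these restrictions decreases as $S$ grows, and it stabilises at some finite $S_1$. A flex of $S_1$ therefore extends uniquely to $S_\infty$. On each leaf it solves an injective linear system, given by the nodes with $S_0$, whose coefficients depend smoothly on the leaf. It thus extends smoothly to all leaves. Near $p$ we obtain $T$-invariant sections $w_i$ of $TM/\C t_i$ with
\[
\Psi(w_i-w_j,t_i,t_j)=0\qquad\text{for all }i,j.
\]
The equations with $i,j\leq3$ say that there is a unique vector field $V$ with $V\equiv w_i\bmod t_i$ for $i\leq3$. The other equations give the same congruence for $i=4,5$.

The normal part of $V$ is a Jacobi field on every leaf, which means that $(\mathcal L_VJ)t_i\in\C t_i$. Since $\mathcal L_VJ$ is antilinear, it vanishes. By unique continuation, the extension of $V$ induces the flex on all leaves passing close to $p$. The same argument applies at every point covered by the first three families, except that there we only know $(\mathcal L_VJ)t_i\in\C t_i$ for $i\le 3$. To deal with the remaining leaves, subtract the extension of $V$. The difference is a family $w_i$ which vanishes for $|a_i|<r''$, $i\leq3$, for some $r''>0$. A leaf with $|a_i|<\frac32r''$ contains an open set covered by such leaves of the other two families, so $w_i$ vanishes on it too. Iterating, the difference vanishes on the first three families, and then on the last two.

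Repeating the construction, we find three disjoint sets $S_1,S_2,S_3$ with these properties. Take their union with the five central leaves, and all nodes except those at $p$. A given node involves no leaf of at least one $S_k$. After this node is deleted, a flex is still induced by a vector field on $S_k$. It is still determined on every other leaf by the nodes with $S_k$.
\end{proof}

\begin{crl}\label{webcor}
A compact, simply-connected nearly Kähler manifold with a $\TT$-action and a web contains closed, simple, immersed curves of arbitrarily large genus.
\end{crl}
\begin{proof}
By Lemma \ref{killing}, the configuration of Proposition \ref{rigid} is tight with $\cK_0=\cK_{\rm sym}$. Theorem \ref{glue} gives a twisted curve of genus at least two. By (a) and (c), all its Jacobi fields come from symmetries. Now apply Lemmas \ref{persist} and \ref{closing}.
\end{proof}

\section{Curves near a maximum of the multi-moment map}\label{maximum}
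\subsection{The linear model}
Let $X$ be the orbit in Theorem \ref{A}. The action and the normal exponential map give analytic coordinates $(z,u)\in\C\times\C^2$ on a cover of a neighbourhood of $X$. They are unitary along $X$, and $\ft=\C$ acts by translation in $z$. Write $u=(u_2,u_3)$, $ju=(\bar u_3,-\bar u_2)$ and $u\wedge u'=u_2u_3'-u_3u_2'$.

Pull back by $(z,u)\mapsto(z,au)$. The resulting structures $J_a$ and $a^{-2}\Psi$ extend analytically to $a=0$. There the $(1,0)$-forms are spanned by $\dd z$ and $\dd u-f(u)\dd\bar z$ for a real-linear map $f$, and after a rotation of $u$
\[
\Psi_0=\dd z\wedge\dd u_2\wedge\dd u_3-\dd z\wedge\dd\bar z\wedge(f(u)\wedge\dd u).
\]
The antilinear part of $f$ is determined by \eqref{structure}. Its complex linear part is trace-free, since $\im\Psi_0$ is closed. Thus
\[
f(u)=-Pu-ju,\qquad P\in\mathfrak{sl}(2,\C).
\]
By \eqref{dnu},
\begin{equation}\label{hess}
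\nu=\nu(X)\big(1-3H(u)\big)+O(|u|^3),\qquad H(u)=-\re(f(u)\wedge u)=|u|^2+\re(Pu\wedge u).
\end{equation}
So the hypothesis of Theorem \ref{A} says that $H$ is positive definite. In particular $f$ is invertible.

Near $X$ we may use as $\beta$ the primitive of $\im\Psi$ obtained by integrating along rays in $u$. Then $a^{-2}\beta$ extends analytically to $a=0$, with value
\begin{equation}\label{beta}
\beta_0=-\tfrac12\im\big(\dd z\wedge(u\wedge\dd u)\big)-H(u)\,\tfrac i2\,\dd z\wedge\dd\bar z.
\end{equation}
We call the $\R^2$-space $M_0=(\C\times\C^2,J_0,\Psi_0,\beta_0)$ the \emph{linear model}. Let $K$ be the identity component of the centraliser of $P$ in $\mathrm{SU}(2)$.

\begin{lma}\label{aut}
A germ of a translation-invariant vector field preserving $J_0$ is the sum of a translation, an element of $\mathfrak k$ and a multiple of the dilation $u\,\partial_u$. The first two are symmetries.
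\end{lma}
\begin{proof}
The $(1,0)$-forms annihilating the image of $\cN$ are the multiples of $\dd z$. So $\dd(Vz)$ is a multiple of $\dd z$. As $Vz$ depends only on $u$, it is constant. After subtracting a translation, $V$ is a holomorphic vector field $Y(u)$ satisfying $\dd Y(f(u))=f(Y(u))$. Differentiating in $\bar u$ gives $\dd Y\circ j=j\circ\dd Y$. One side is holomorphic in $u$ and the other antiholomorphic, so $\dd Y$ is a constant element of $\R\oplus\mathfrak{su}(2)$. It commutes with $P$, and $f(Y(0))=0$ gives $Y(0)=0$.
\end{proof}

\subsection{A web of tori in the linear model}
\begin{lma}\label{linweb}
The linear model has a web whose leaves are graphs of doubly periodic solutions of $\partial_{\bar z}u=f(u)$.
\end{lma}
\begin{proof}
The graph of a solution has tangent line spanned by $(1,\pi)$, where $\pi=\partial_zu$. For two graphs through the same point and $\xi\in\ft=\C$,
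\[
\Psi_0\big(\xi,(1,\pi),(1,\pi')\big)=\xi\,\pi\wedge\pi'+\bar\xi\,f(u)\wedge(\pi'-\pi),\qquad c_e=|\pi-\pi'|^2.
\]
So \eqref{node} holds exactly when
\begin{equation}\label{trans}
|\pi\wedge\pi'|\neq|f(u)\wedge(\pi-\pi')|.
\end{equation}

We start from plane waves, which are the linear analogues of the circle-invariant curves of \cite{As}. For $|\zeta|=1$, a function of $\re(\bar\zeta z)$ is a solution if $u'=2\bar\zeta f(u)$, and then $\pi=\bar\zeta^2f(u)$. This linear flow preserves the definite form $H$. Hence $\C^2=\Pi_+(\zeta)\oplus\Pi_-(\zeta)$ splits into invariant real planes, on which it rotates with frequencies $k_\pm(\zeta)>0$. Neither plane is a complex line, since such a line would be invariant under $j$.

On some arc of values of $\zeta$, these data can be chosen to depend smoothly on $\zeta$. The wave vectors $k_\pm(\zeta)\zeta$ lie on the real characteristic curve of the equation. This curve is algebraic, and it is bounded by ellipticity. So it contains no straight segment.

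Take $\zeta_1,\zeta_2,\zeta_3$ in the arc with $\zeta_1^2\neq\zeta_3^2$, and at first let $\zeta_2=\zeta_1$. Consider sums of three waves, from $\Pi_+(\zeta_1)$, $\Pi_-(\zeta_2)$ and $\Pi_\pm(\zeta_3)$. Their value at $z=0$ is arbitrary. Among those with a given value $u_0$, the slope $\pi$ at $z=0$ ranges over
\[
\pi_0+\ell_\pm,\qquad \pi_0=\bar\zeta_1^2f(u_0),\qquad \ell_\pm=(\bar\zeta_3^2-\bar\zeta_1^2)\zeta_3\,\Pi_\pm(\zeta_3).
\]
The planes $\ell_\pm$ are complementary and totally real. Choose $d_1,\dots,d_4\in\ell_+$ with no three collinear, and $d_5\in\ell_-$, such that $d_i\wedge d_k\neq0$ for $i\neq k$. For large $\tau$, the five slopes $\pi_0+\tau d_i$ satisfy \eqref{trans} pairwise, because the left side grows like $\tau^2$. The first four are in general position in a real projective plane, which does not contain the fifth.

These properties survive small changes of the $\zeta_i$, made separately for each of the five solutions. First make the three wave vectors $\kappa_1,\kappa_2,\kappa_3$ pairwise independent, with the tangents to their curves not all parallel. Write $\kappa_3=b_1\kappa_1+b_2\kappa_2$. Then
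\[
\dot b_1\kappa_1+\dot b_2\kappa_2=\dot\kappa_3-b_1\dot\kappa_1-b_2\dot\kappa_2,
\]
so $(b_1,b_2)$ is a submersive function of $(\zeta_1,\zeta_2,\zeta_3)$. A further small change makes $b_1,b_2$ rational. All sums of the three waves are then doubly periodic, so their graphs are twisted tori. Varying the value at $z=0$ in a transversal plane gives the five foliations.
\end{proof}

Call a twisted curve in $M_0$ \emph{regular} if its genus is at least two and its space of Jacobi fields is $\ft\oplus\mathfrak k\oplus\R\,u\partial_u$.

\begin{prop}\label{regweb}
The linear model has a web whose leaves are regular curves.
\end{prop}
\begin{proof}
Apply Proposition \ref{rigid} to the web of Lemma \ref{linweb}. By Lemma \ref{aut}, the flexes are spanned by the symmetries and the dilation. For $\alpha=\dd z$, the normal part of $\alpha^\sharp$ is $-f(u)\dd\bar z$. Therefore
\[
\langle u\partial_u,\alpha^\sharp\rangle=-2\int H(u)\,\tfrac i2\,\dd z\wedge\dd\bar z\neq0.
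\]
So the configuration is tight, and the curves of Theorem \ref{glue} are regular.

Act on these curves by translations, $K$ and dilations. By (a), this realises a normal displacement $\lambda(s+o(1))$ for all $s$ in a fixed ball in $\cK$. For each of the five leaves through $p$, let $s$ range over the plane of Jacobi fields given by its foliation. The resulting discs foliate a ball about $p$ of radius comparable to $\lambda$. Their tangent lines converge to the original ones as $\lambda\to0$, so they form a web for small $\lambda$.
\end{proof}

\subsection{From the model to the manifold}
The groups $K$ and $\R^{>0}$ do not act on $M$, so a regular curve need not deform together with its whole orbit. The next lemma shows that this failure can only help.

\begin{lma}\label{alt}
For a regular curve $\varphi$ in $M_0$, at least one of the following holds.
\begin{itemize}
\item[(i)] Twisted curves in $M$, near $X$ and of the same genus as $\varphi$, realise a non-empty open set of monodromies.
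\item[(ii)] The family of all twisted $J_0$-curves near $\varphi$ extends smoothly to a family of twisted $J_a$-curves for small $a\geq0$.
\end{itemize}
\end{lma}
\begin{proof}
For $k\in K$, pull back the structure of $M$ by $(z,u)\mapsto(z,aku)$. The reduction of section \ref{background} gives surfaces $\varphi_{a,k,m}$ near $\varphi$ which are holomorphic modulo $E$. They depend analytically on $(a,k,m)$, and they are independent of $k$ at $a=0$. Let $\Phi(a,k,m)$ be the value of $\cA$ on the corresponding surface in $M$. Then
\[
\Phi=a^2\big(\tau(m)+O(a)\big),\qquad \tau(m)=\int\varphi_{0,1,m}^*\beta_0.
\]
In the rescaled coordinates, the variations $a\partial_a$ and $\partial_k$ of the surface in $M$ differ by $O(a)$ from the dilation and from $\mathfrak k$. Moreover, $\ft$ preserves $\cA$. By $(*)$, every critical point of $\Phi(\cdot,\cdot,m)$ with small $a>0$ is a twisted curve in $M$. Similarly, since dilations scale $\beta_0$, the twisted $J_0$-curves near $\varphi$ are exactly the surfaces $\varphi_{0,1,m}$ with $\tau(m)=0$, moved by translations, $K$ and dilations.

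The differential of $\tau$ does not vanish. To see this, vary the monodromy by scaling $z$. The two terms of \eqref{beta} have degrees one and two in $z$, and their integrals over $\varphi$ add up to zero. As $\varphi$ is critical for $\cA$, the derivative of $\tau$ equals the integral of the second term, which is negative. So we may use coordinates $m=(\tau,m')$.

The equation $a^{-1}\partial_a\Phi=0$ defines an analytic hypersurface $Z$, which is a graph $\tau=O(a)$ over $(a,k,m')$. Put
\[
I=\partial_\tau\Phi=a^2(1+O(a)),\qquad \Theta=\Phi-\tau I.
\]
Then $(\sqrt I,k,m')$ are analytic coordinates on $Z$, and on $Z$
\begin{equation}\label{legendre}
\dd\Theta=-\tau\,\dd I+\partial_k\Phi\,\dd k+\partial_{m'}\Phi\,\dd m'.
\end{equation}
So the critical points of $\Theta(I,\cdot,m')$ on $K$, for $I>0$, are twisted curves in $M$. Their monodromies form a bounded subanalytic set \cite{BM}.

Suppose that (i) fails. Then this set has measure zero. So for almost every $m'$, only finitely many values of $\tau$ occur at critical points. As $\tau=O(a)$, all critical points with small $I$ then have $\tau=0$.

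The function $I\mapsto\max_K\Theta$ is locally Lipschitz. By \eqref{legendre}, its derivative is almost everywhere equal to $-\tau$ at a maximiser, which is zero. The function tends to zero as $I\to0$, so it vanishes for small $I$. The same holds for $\min_K\Theta$. By analyticity, $\Theta$ vanishes identically. Now \eqref{legendre} shows that $Z=\{\tau=0\}$ and that all its points are critical. Hence $\varphi_{a,k,m}$ is holomorphic whenever $\tau(m)=0$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Lemma \ref{alt} to the five leaves through the base point of the web in Proposition \ref{regweb}. If (i) holds for one of them, Lemma \ref{closing} applies. Otherwise all five families deform to $J_a$. Being a web is an open condition, and $c_e>0$ is automatic in $M$. So for small $a>0$ we obtain a web in $M$, and Corollary \ref{webcor} applies.
\end{proof}

\section{Examples}\label{examples}
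\subsection{The Foscolo--Haskins manifolds}
On the inhomogeneous $S^6$ and $S^3\times S^3$ of \cite{FH}, the group $\mathrm{SU}(2)\times\mathrm{SU}(2)$ acts by automorphisms with cohomogeneity one. The principal isotropy group is the diagonal circle. The singular isotropy groups are the diagonal $\mathrm{SU}(2)$ or the product of one factor with a circle. Let $\TT$ be a maximal torus, divided by its finite kernel.

\begin{prop}\label{FHprop}
On these manifolds, a positive maximum of $\nu$ is non-degenerate. Hence they contain closed, simple, immersed $J$-holomorphic curves of arbitrarily large genus.
\end{prop}
\begin{proof}
Let $\mathfrak s_1,\mathfrak s_2$ be the two copies of $\mathfrak{su}(2)$, viewed as vector fields, with $\xi_i\in\mathfrak s_i$. The pairing $b=\omega|_{\mathfrak s_1\times\mathfrak s_2}$ vanishes on the singular orbits, by invariance under the isotropy group. So a positive maximum $p$ lies on a principal orbit.

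Let $\eta_1+\eta_2$ generate the isotropy algebra at $p$. Since $\eta_2=-\eta_1$ at $p$, invariance gives $b(\eta_1,\cdot)=b(\cdot,\eta_2)=0$ there. As $p$ is critical, the kernel of $b(\cdot,\xi_2)$ is $\xi_1^\perp$. Thus $\eta_1\perp\xi_1$ in $\mathfrak s_1$, and likewise in $\mathfrak s_2$. After scaling, we have bases $(\xi_i,\eta_i,\eta_i')$ with $[\xi_i,\eta_i]=\eta_i'$ and cyclically.

The isotropy circle acts on $T_pM$ with weights $(0,1,-1)$. The fixed line is $\C\eta_1$, and it is orthogonal to $\xi_i$ and $\eta_i'$. The generator is complex linear and takes $\xi_i$ to $\pm\eta_i'$, with a common sign. The torus orbit is holomorphic, so at $p$
\[
\xi_2=c\,\xi_1,\qquad \eta_2'=c\,\eta_1',\qquad |\eta_1'|=|\xi_1|,\qquad \nu=|\xi_1|^2\im c
\]
for some $c\in\C$.

For infinitesimal automorphisms, $\dd\omega(A_1,A_2,A_3)$ is the cyclic sum of $\omega([A_1,A_2],A_3)$. Put $\psi=\Psi(\eta_1,\eta_1',\xi_1)$. It follows that $\psi$ and $\Psi(\eta_2,\eta_2',\xi_2)=-c^2\psi$ are real, and that $3\im(c\psi)=\nu$. So $c$ is imaginary. Moreover $|\xi_1|^2=3\psi\leq3|\eta_1||\xi_1|^2$, that is, $|\eta_1|\geq\frac13$.

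By \eqref{dnu}, $\Hess\nu(\eta_1,\cdot)=-3\im\Psi(\eta_1',\xi_2,\cdot)$. This vanishes on the orthogonal complement of $\eta_1$ and equals $-\nu$ on $\eta_1$. So $\eta_1$ is an eigenvector with eigenvalue in $[-9\nu,0)$. By \eqref{hess}, $J\eta_1$ is an eigenvector too, and the two eigenvalues add up to $-12\nu$. Both are therefore negative.

The remaining normal directions are represented by $\eta_1'$ and $\eta_2'$. There we have $\Hess\nu(\eta_i',\eta_i')=-\nu$ and $\Hess\nu(\eta_1',\eta_2')=b(\eta_1,\eta_2)=0$.
\end{proof}

\subsection{Embedded curves in $S^3\times S^3$ and $S^6$}
In these two spaces we can build a web directly from spheres. On $S^3\times S^3$ the group $G=\mathrm{SU}(2)^3$ acts, and we let $\TT$ act by left multiplication on the two factors. We use the translates of the $J$-holomorphic sphere \cite{BDDV}
\[
n\mapsto\big(e^{-\pi n/3},e^{\pi n/3}\big),\qquad n\in S^2\subset\im\mathbb H.
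\]
On $S^6\subset\C^3\oplus\R$, with coordinates $(z_1,z_2,z_3,h)$, let $G=G_2$ and let $\TT$ be the diagonal torus of $\mathrm{SU}(3)$. We use the $J$-holomorphic great spheres, which form an eight-dimensional family.

\begin{lma}\label{generic}
A generic finite collection of these spheres avoids the non-free orbits. Its image in the quotient by $\TT$ is an immersed surface whose only singularities are transversal double points.
\end{lma}
\begin{proof}
The non-free orbits form a set of dimension at most two, and $G$ is transitive. So Sard's theorem gives the first claim, as well as all conditions involving more than one sphere. It remains to consider a single sphere.

For $S^3\times S^3$ the quotient is $S^2\times S^2$. Up to a rotation, the sphere maps to it by $n\mapsto(R_n\alpha,R_n^{-1}\alpha')$. Here $R_n$ is the rotation through $2\pi/3$ about $n$, and $\alpha,\alpha'\in S^2$ are arbitrary parameters. A fibre of the first component is the intersection of a great circle of $S^3$ with a small two-sphere, so there are no triple points. For $n\neq n'$ the rotations $R_{n'}^{-1}R_n$ and $R_{n'}R_n^{-1}$ have non-degenerate fixed points on $S^2$. So the double point equations are submersive in $(\alpha,\alpha')$. Finally, a tangent direction in the kernel of the differential determines $\alpha$ and $\alpha'$ up to sign, and there is only a three-dimensional set of tangent directions.

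For $S^6$, the group $G_2$ is transitive on the eleven-dimensional unit tangent bundle. The vectors tangent to torus orbits form a seven-dimensional subset, so a generic sphere is immersed in the quotient. The group is also transitive on pairs of points at a given distance. On a great sphere, the distance has no critical points other than equal or antipodal pairs. Antipodal points lie in the same orbit only on the three-dimensional set $h=z_1z_2z_3=0$. So the double points are generically transversal.

To exclude triple points, let $x\in S^6$ and $g=(g_1,g_2,g_3)\in\TT$ satisfy $h(x\times gx)\neq0$. The unique sphere through $x$ and $gx$ meets $\{h=h(x)\}$ in a circle. Its points in the orbit of $x$ are common zeros, on this circle, of the polynomials $|z_k|^2-|z_k(x)|^2$ and $z_1z_2z_3-(z_1z_2z_3)(x)$. The number of common zeros on the complexified circle, counted with multiplicity, is Zariski upper semicontinuous in $(x,g)$.

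Take $h(x)=0$, with $x$ and $g$ otherwise generic. The circle consists of points $b_1x+b_2gx$. The quadratic equations become $b_1^2+b_2^2+2b_1b_2\re g_k=1$ for $k=1,2,3$. They have the four simple solutions $\pm x,\pm gx$ and none at infinity, and the cubic equation excludes two of these. So the number is two outside a subvariety of dimension at most seven in $S^6\times\TT$. A generic sphere contains no pair from this subvariety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
At a point of $S^6$, every complex line is tangent to one of our spheres. At a point of $S^3\times S^3$, the isotropy group acts as $\mathrm{SO}(3)$ on $\C^3$. The tangent line of a sphere is rotated by a circle subgroup, so the tangent lines form the null conic. In both cases the products $t\times t'$ fill a dense set of directions. So on a free orbit, generic pairs satisfy \eqref{node}. A complex conic does not lie in a real projective plane. Hence five generic tangent lines, together with suitable translates of their spheres, form a web.

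Proposition \ref{rigid} gives a tight configuration of spheres with $\cK_0=\cK_{\rm sym}$. This is a rank condition, so it persists when each sphere is moved slightly by $G$. We can thus arrange the conclusion of Lemma \ref{generic}. Declare all remaining double points in the quotient to be nodes as well. The configuration stays tight.

The twisted curve given by Theorem \ref{glue} is embedded in the quotient for small $\lambda$. Away from the nodes this follows from (a). Near a node, the differential of the quotient map is an isomorphism on $\C t\oplus\C t'$. By (b), the projected neck differs from a linear image of the conic $\{xy=\varepsilon\}$ by a map with small Lipschitz constant for the intrinsic metric. Intrinsic and Euclidean distances on the conic are comparable uniformly in $\varepsilon$, so the projected neck is embedded.

By Lemma \ref{persist}, the same holds for all nearby monodromies $m$. If $m$ has finite image $\Gamma$, the $\Gamma$-cover is a closed embedded curve in $M$. Its genus is $1+|\Gamma|(g-1)$, where $g\geq2$ is the genus of the twisted curve. This is arbitrarily large.

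Now let $M=S^6$. We may take $\Gamma$ almost dense in $\TT$. The closed curve then passes close to each sphere of the configuration, and these span $\R^7$. So it is linearly full.

On a null-torsion curve which is not totally geodesic, the curvature of the second normal bundle is a fixed non-zero multiple of the area form \cite{Br1}. So the areas of twisted null-torsion curves lie in a discrete set. In our family, however, the area $3\cA$ is not constant in $m$. Indeed, changing the monodromy by $\xi\in\ft$ across a neck changes $\cA$ at the rate $\pm\oint\iota_\xi\beta$, integrated around the neck. The corresponding integral for $U^+$ vanishes, since $\dd\iota_\xi\beta=-\iota_\xi\im\Psi$ vanishes on holomorphic discs. By \eqref{force}, the rate is
\[
\pm2\pi\re(\varepsilon_eB_e\xi)+o(\eta),
\]
which is non-zero for suitable $\xi$. So the monodromy can be chosen in an open set on which the torsion does not vanish identically.
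\end{proof}

\end{document}
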